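# A mirror theorem for Welschinger invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a real symplectic four-manifold with connected real locus, we show that the Legendre transform of the generating function of Welschinger invariants solves the quantum differential equation of the ambient manifold, which is linear. We identify the solution for every real blow-up of the plane. This gives closed formulas for the counts of real rational curves through real points in $\mathbb P^2$, $\mathbb P^3$, the quadric surfaces and the toric del Pezzo surfaces. The same method gives the Solomon–Tukachinsky invariants with boundary point constraints of all odd-dimensional projective spaces. For the plane, the generating function is the inverse of a hypergeometric series and is parametrized by the $j$-function. We deduce exact asymptotics for the Welschinger invariants of $\mathbb P^2$ and $\mathbb P^3$.

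## 1. Introduction

The Welschinger invariant $W_{d,l}$ counts real rational plane curves of degree $d$ through $3d-1-2l$ generic real points and $l$ generic conjugate pairs of points. Each curve is weighted by $(-1)^{\#\text{isolated real nodes}}$ [W1]. The numbers $W_d=W_{d,0}$ begin $1,1,8,240,18264,\dots$ They are the open Gromov–Witten invariants of the non-orientable Lagrangian $\mathbb{RP}^2\subset\mathbb{CP}^2$. Kedar and Solomon [KS] constructed the Fukaya $A_\infty$ algebra of a non-orientable Lagrangian with the aim of extending such invariants and understanding their structure. That structure is the subject of this paper.

### Previous results

Welschinger invariants can be computed in several ways:

- by tropical enumeration and floor diagrams [Mik, BM];
- by Caporaso–Harris type recursions [IKS2, ABL];
- by a localization sum over graphs [NZ];
- by Solomon's open WDVV equations [HS, Ch, CZ, ST2], which are nonlinear recursions.

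Closed formulas are known for certain weighted sums of Welschinger numbers [FK]. To our knowledge there was none for $W_d$ or its analogue in $\mathbb P^3$. Brugallé [Br] remarked that it seems very difficult to extract qualitative information from the open WDVV equations.

The known growth estimates are logarithmic. Itenberg, Kharlamov and Shustin [IKS1] proved that $\log W_{d,l}=3d\log d+O(d)$ for $l\le3$, and [BM] gives a logarithmic asymptotic for $\mathbb P^3$. For the numbers $N_d$ of complex rational plane curves, full asymptotic expansions are known [DI, GTX].

### Results

For $N\ge3$ define a series $f_N$ and its compositional inverse $g_N$ by
$$
f_N(x)=\sum_{m\ge0}(-1)^m\big((2m-1)!!\big)^N\frac{x^{Nm+1}}{(Nm+1)!},\qquad
g_N(s)=\sum_{m\ge0}w_{N,m}\frac{s^{Nm+1}}{(Nm+1)!}.
$$
Here $(-1)!!=1$. By Lagrange inversion,
$$w_{N,m}=(Nm)!\,[x^{Nm}]\big(x/f_N(x)\big)^{Nm+1}.$$
The first values are $w_{3,m}=1,1,8,240,18264$ and $w_{4,m}=1,1,45,14589$.

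**Theorem 1 (closed formulas).**

(a) $W_d=w_{3,d-1}$ for all $d\ge1$.

(b) Let $n\ge3$ be odd. Let $\mathrm{OGW}_{d,k}$ be the Solomon–Tukachinsky invariant [ST1] of $(\mathbb{CP}^n,\mathbb{RP}^n)$ in degree $d$, with $k\ge1$ boundary point constraints and no interior constraints. It vanishes unless $(d,k)=((n-1)m+1,\,(n+1)m+2)$ for some $m\geq0$, and then
$$\mathrm{OGW}_{d,k}=(-1)^{m(n-1)/2}\,w_{n+1,m}\,\mathrm{OGW}_{1,2}.$$
In particular, the Welschinger invariant [W2] of $\mathbb P^3$ in degree $2m+1$ with $4m+2$ real points has absolute value $w_{4,m}$.

(c) Let $W^Q_d$ be the Welschinger invariant of the ellipsoid in bidegree $(d,d)$ with $4d-1$ real points. Then
$$\sum_{d\ge1} W^Q_d\,\frac{s^{4d-2}}{(4d-2)!}=\tfrac12\,g_4(s)^2 .$$

**Theorem 2 (modularity).** Let $\tau=\frac12+iv$ with $v\ge\sqrt3/2$, and put $s=2\pi(v^2-\frac34)\,|\eta(\tau)|^4$. Then $f_3\big(\frac18\sqrt[3]{-j(\tau)}\big)=s$. Consequently, for $v$ near $\sqrt3/2$,
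$$\sum_{d\ge1}W_d\,\frac{s^{3d-2}}{(3d-2)!}=\frac18\sqrt[3]{-j(\tau)} .$$

**Theorem 3 (asymptotics).** Let $N\in\{3,4\}$. The series $f_N$ continues analytically along $[0,\infty)$ and has a smallest positive critical point $x_N$. Put $s_N=f_N(x_N)$.

(a) With $k=Nm+1$,
$$w_{N,m}=N\sqrt{\frac{s_N}{2\pi\,|f_N''(x_N)|}}\;\frac{k!}{k^{3/2}\,s_N^{\,k}}\,\big(1+O(1/k)\big).$$

(b) The constant $\kappa=x_3s_3^2/27-1/2$ is positive. For every fixed $l$,
$$W_{d,l}\sim(\kappa/d)^l\,W_d\qquad(d\to\infty).$$

Numerically, $s_3\approx2.56822$, $x_3\approx13.74$ and $\kappa\approx2.856$. The constant factor in (a) for $N=3$ is about $43.4$. Since $N_d/(3d-1)!\sim b\,a^dd^{-7/2}$ with $a\approx0.138$ [DI, GTX], the ratio $W_d/N_d$ is asymptotic to a constant times $d\,(as_3^3)^{-d}$, where $(as_3^3)^{-1}\approx0.43$.

Part (b) gives $W_{d,0}>W_{d,1}>\dots>W_{d,l}>0$ for fixed $l$ and large $d$. So the positivity and monotonicity predicted in [IKS1, Conjecture 6], which fail in general [ABL], hold for the plane in this range.

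These results come from a general statement. Let $(X,\omega,\phi)$ be a closed simply connected real symplectic four-manifold with non-empty connected real locus. Identify $H^2$ with $H_2$, and put
$$H_-=\{a\in H_2(X;\mathbb R):\phi_*a=-a\},\qquad V=\mathbb R\mathbf 1\oplus H_-\oplus\mathbb R\,\mathrm{pt},\qquad \ell(B)=c_1\cdot B-1 .$$
Let $W_{B,l}$ be the Welschinger invariant in class $B$ with $l$ conjugate pairs. Define
$$\Omega=\sum_{B\neq0}\ \sum_{k+2l=\ell(B)}W_{B,l}\,T^B\,\frac{s^k}{k!}\frac{t^l}{l!},\qquad \lambda=\partial_s\Omega .$$
Set $\partial_aT^B=(a\cdot B)T^B$ for $a\in H_-$, and $\partial_{\mathrm{pt}}=\partial_t$. Subscripts on $\Omega$ and $\lambda$ denote derivatives. Let $\star$ be the big quantum product of $X$ at the point $2t\cdot\mathrm{pt}$, with Novikov variables specialized to
$$q^A=(-1)^{A\cdot\phi_*A}\,T^{A-\phi_*A}.$$

Assume $\lambda_s\ne0$, and take $x=\lambda$ as an independent variable in place of $s$. The partial derivatives in the new variables are
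$$D_x=\lambda_s^{-1}\partial_s,\qquad D_a=\partial_a-\lambda_aD_x. \tag{1}$$
Put $D_{\mathbf 1}=-D_x$.

**Theorem 4 (mirror theorem).** The Legendre transform $G=s\lambda-\Omega$ and the inverse function $s=D_xG$ both satisfy the quantum differential equation
$$D_aD_bF=D_{\mathbf 1}D_{a\star b}F\qquad(a,b\in V). \tag{2}$$

Now let $X$ be the blow-up of $\mathbb P^2$ at $r$ real points and $r'$ conjugate pairs. Its real locus is the non-orientable surface $\#^{r+1}\mathbb{RP}^2$. Let $L$ be the class of a line. For $i\le r$ let $E_i$ be the real exceptional classes, and for $r<i\le r+r'$ let $E_i$ be the sums of conjugate exceptional classes. Put
$$\varepsilon_i=-E_i^2\in\{1,2\},\qquad T=T^L,\qquad y_i=T^{-E_i}.$$
The equation $x=\lambda$ has a formal solution $s=S\in\mathbb R[T^{\pm1}][[x,t,y]]$. Give $T,x,t,y_i$ the degrees $3,2,-2,-\varepsilon_i$.

**Theorem 5 (all real blow-ups of the plane).**

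(a) $S$ is the only power series solution of (2) that is homogeneous of degree $-1$ and has linear part $x/T-y_1-\dots-y_r$.

(b) In each monomial of $S$, at most one of $y_1,\dots,y_r$ has an odd exponent.

(c) Let $(r,r')=(3,0)$. Let $C$ run over the six $(-1)$-curves, and put $e(\beta)=-c_1\cdot\beta-\frac12$. Then
$$S|_{t=0}=\frac{\pi^{3/2}}2\big(\Sigma_L-\Sigma_{E_1}-\Sigma_{E_2}-\Sigma_{E_3}\big),$$
where
$$\Sigma_B=\sum_{\beta\in-\frac B2+H_2(X;\mathbb Z)}\frac{T^{2\beta}\,(2x)^{e(\beta)}}{\Gamma(1+e(\beta))\prod_C\Gamma(1+C\cdot\beta)} .$$

Every toric del Pezzo surface with its standard real structure is a blow-down of the surface in (c). So (c) gives the counts through real points on all of them.

### Sources and scope

The geometric inputs are the open WDVV relations of [Ch, CZ, ST2], the axioms of [ST1], and Givental's mirror theorem [Gi]. We state them where they are used.

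A link between open WDVV equations and the Landau–Ginzburg superpotentials of Frobenius manifolds is known [Alc, Alm1]. Lemma 6 below is an elementary form of it, and we claim no novelty for the change of variables itself. The modularity of the periods of the quantum cohomology of $\mathbb P^2$ is due to Dubrovin [Du] and Milanov [Mil]; see also [Alm2]. The series $\Sigma_B$ are $\Gamma$-series in the sense of [GKZ]. What is new is the identification of real curve counts with explicit solutions of (2), and its consequences.

Theorem 1 suggests that the numbers $w_{n+1,m}$ also give the invariants of $\mathbb{RP}^n$ for even $n\ge4$ envisaged in [KS]. We do not prove this.

## 2. Proof of Theorem 4

**Lemma 6.** Work in a commutative ring with an element $s$ and commuting derivations $\partial_s,\partial_a$, where $\partial_ss=1$ and $\partial_as=0$. Let $\lambda=\partial_s\Omega$, and suppose $\lambda_s$ is invertible. Then the derivations (1) commute. Suppose moreover that, for some $a,b$,
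$$\lambda_a\lambda_b-\Omega_{ab}\lambda_s=c^0+\sum_ic^i\lambda_i,\qquad \partial_sc^0=\partial_sc^i=0. \tag{3}$$
Then $F=s\lambda-\Omega$ and $F=s$ both satisfy
$$D_aD_bF=c^0D_x^2F-\sum_ic^iD_xD_iF .$$

*Proof.* We have $D_x\lambda=1$ and $D_a\lambda=0$. A commutator of two of the derivations (1) is therefore a multiple of $\partial_s$ that kills $\lambda$, so it vanishes.

For $G=s\lambda-\Omega$ we have $D_xG=s$ and $D_aG=-\Omega_a$. Hence
$$D_aD_bG=\frac{\lambda_a\lambda_b-\Omega_{ab}\lambda_s}{\lambda_s},\qquad D_x^2G=\frac1{\lambda_s},\qquad D_xD_iG=-\frac{\lambda_i}{\lambda_s}.$$
Dividing (3) by $\lambda_s$ gives the equation for $G$. Applying $D_x$ gives it for $s$. ∎

When $x=\lambda$ has a formal solution $s=S$, the chain rule identifies $D_x,D_a$ with the ordinary derivatives $\partial_x,\partial_a$ acting on $S$.

It remains to prove (3) for all $a,b\in V$. Let $N_A$ be the genus zero Gromov–Witten invariant in class $A$ with $\ell(A)$ point constraints. Put $n_A=N_Aq^A(2t)^{\ell(A)}/\ell(A)!$, and let primes denote $\partial_t$. For $a,b\in H_-$,
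$$
\begin{aligned}
a\star b&=(a\cdot b)\,\mathrm{pt}+\textstyle\sum_A(a\cdot A)(b\cdot A)\big(n_AA+\tfrac12n_A'\mathbf 1\big),\\
a\star\mathrm{pt}&=\textstyle\sum_A(a\cdot A)\big(\tfrac12n'_AA+\tfrac14n_A''\mathbf 1\big),\\
\mathrm{pt}\star\mathrm{pt}&=\textstyle\sum_A\big(\tfrac14n''_AA+\tfrac18n_A'''\mathbf 1\big).
\end{aligned}\tag{4}
$$
The map $A\mapsto q^A$ is multiplicative, so $\star$ is associative. It preserves $V$ because $n_{-\phi_*A}=n_A$. Since $\partial_bn_A=2(b\cdot A)n_A$, the formulas (4) give $\partial_t(a\star b)=\partial_b(a\star\mathrm{pt})$.

Set $\lambda_{\mathbf 1}=1$ and $\Omega_{\mathbf 1,b}=0$. Extend subscripts linearly, keeping coefficients outside the derivatives. Define
$$
\begin{aligned}
R_{a,b}&=\lambda_a\lambda_b-\Omega_{a,b}\lambda_s-\lambda_{a\star b},\\
P_{a,b}&=\Omega_{a\star b,\mathrm{pt}}+\Omega_{a,b}\lambda_{\mathrm{pt}}-\Omega_{a\star\mathrm{pt},b}-\Omega_{a,\mathrm{pt}}\lambda_b .
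\end{aligned}
$$
Solomon's relations were proved by Chen [Ch] and are stated with Welschinger's signs in [CZ, Theorem 1]. They say that
$$R_{a,b}=0,\qquad P_{a,b}=0\qquad(a,b\in H_-). \tag{5}$$

To obtain this form from [CZ], take $H_1=a$ and $H_2=b$. Multiply their relations (SWDVV1) and (SWDVV2) by
$$T^B\frac{s^{k-1}t^{l-1}}{(k-1)!\,(l-1)!}\qquad\text{and}\qquad T^B\frac{s^kt^{l-2}}{k!\,(l-2)!},$$
respectively, and sum. The terms quadratic in Welschinger invariants give $\lambda_a\lambda_b-\Omega_{a,b}\lambda_s$ and $\Omega_{a,\mathrm{pt}}\lambda_b-\Omega_{a,b}\lambda_{\mathrm{pt}}$. Each $N_A$ occurs with the sign $(-1)^{\ell(A)+(A-\phi_*A)^2/2}$, which equals $-(-1)^{A\cdot\phi_*A}$ because $c_1\cdot A\equiv A^2 \pmod 2$. These terms give the quantum corrections in (4).

For $a,b\in H_-$, direct expansion gives
$$\partial_tR_{a,b}-\partial_bR_{a,\mathrm{pt}}=-\partial_sP_{a,b}, \tag{6}$$
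$$R_{a\star b,\mathrm{pt}}+R_{a,b}\lambda_{\mathrm{pt}}-R_{a\star\mathrm{pt},b}-R_{a,\mathrm{pt}}\lambda_b=-\lambda_sP_{a,b}. \tag{7}$$
Identity (6) uses $\partial_t(a\star b)=\partial_b(a\star\mathrm{pt})$, and (7) uses associativity.

Take $b=[\omega]$ in (6). By (5), $\partial_{[\omega]}R_{a,\mathrm{pt}}=0$. Every $T^B$ occurring in $R_{a,\mathrm{pt}}$ has $[\omega]\cdot B>0$, so $R_{a,\mathrm{pt}}=0$. Also $R_{\mathbf 1,c}=0$ for all $c\in V$, by definition. Identity (7) with $a=b=[\omega]$ now reduces to $[\omega]^2R_{\mathrm{pt},\mathrm{pt}}=0$.

Thus $R$ vanishes on $V\times V$. Lemma 6, applied in the fraction field of the Novikov ring over $\mathbb R[s,t]$, proves Theorem 4. ∎

## 3. Proof of Theorem 1

Write $\vartheta=T\partial_T$.

**(a) The plane.** At $t=0$ we have $L\star L=\mathrm{pt}$ and $L\star\mathrm{pt}=-T^2\mathbf 1$. So at $t=0$ equation (2) gives
$$\vartheta^2S=-\partial_x\partial_tS,\qquad \vartheta\,\partial_tS=-T^2\partial_x^2S. \tag{8}$$
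Hence $\vartheta^3S=T^2\partial_x^3S$.

Now $\lambda|_{t=0}=\sum W_dT^ds^{3d-2}/(3d-2)!$ with $W_1=1$, so its inverse has the form
$$S|_{t=0}=\sum_{m\ge0}a_mT^{-2m-1}\frac{x^{3m+1}}{(3m+1)!},\qquad a_0=1 .$$
The differential equation says $a_{m+1}=-(2m+1)^3a_m$. Therefore $S=f_3$ at $t=0$, $T=1$. ∎

**(b) Odd-dimensional projective spaces.** Put $N=n+1$, and let $h$ be the hyperplane class. Let $\Omega(T,s,t_0,\dots,t_n)$ be minus the enhanced superpotential of [ST2] for a point-like bounding chain. Here $t_i$ is dual to the chosen lift of $h^i$ to relative cohomology. The variable $T$ records the degree in $H_2(\mathbb{CP}^n,\mathbb{RP}^n)=\mathbb Z$, in which a complex line has degree $2$. With $\lambda=\partial_s\Omega$,
$$\lambda|_{t=0}=-\sum_{d}\sum_{k\geq1}\mathrm{OGW}_{d,k}\,T^d\frac{s^{k-1}}{(k-1)!}.$$
We use the following known facts.

1. *Open WDVV* [ST2, the point-like case]. We have $\lambda_i\lambda_j-\Omega_{ij}\lambda_s=\lambda_{h^i\star h^j}$, where $\star$ is the big quantum product with $q=\epsilon T^2$. The sign is $\epsilon=(-1)^{w_{\mathfrak s}(\text{line})}$, where the class $w_{\mathfrak s}$ restricts to $w_2(\mathbb{RP}^n)$. Thus $\epsilon=(-1)^{N/2}$.
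2. *Unit and divisor axioms* [ST1, Theorem 4]. We have $\lambda_0=1$ and $\lambda_1=\frac12\vartheta\lambda$.
3. *Degree axiom* [ST1, Theorem 4]. The constraints determine the degree. In particular, $\mathrm{OGW}_{d,k}=0$ unless $(k-2)(n-1)=(d-1)(n+1)$.
4. *Initial value* [ST2]. The number $c=\mathrm{OGW}_{1,2}$ equals $\pm2$.

Set $t_0=0$. By fact 3, the terms of $\lambda|_{t=0}$ have $(d,k)=(1+j(n-1)/2,\ 2+jN/2)$ with $j\ge0$. So $\lambda$ has a formal inverse $S\in\mathbb R[T^{\pm1}][[x,t_1,\dots,t_n]]$, and
$$S|_{t=0}=\sum_{j\ge0}b_jT^{-1-j}\frac{x^{1+jN/2}}{(1+jN/2)!},\qquad b_0=-1/c .$$
By fact 2, $\partial_1S=\frac12\vartheta S$. At $t=0$ we have $h\star h^i=h^{i+1}$ for $i<n$, and $h\star h^n=\epsilon T^2$. So at $t=0$ Lemma 6 gives
$$\tfrac12\vartheta\,\partial_iS=-\partial_x\partial_{i+1}S\quad(1\le i<n),\qquad \tfrac12\vartheta\,\partial_nS=\epsilon T^2\partial_x^2S .$$
The left side of the last equation has no $T^0$ term, so $b_1=0$.

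Eliminating the $\partial_iS$ gives $(\frac12\vartheta)^NS=\epsilon T^2\partial_x^NS$, that is,
$$b_{j+2}=\epsilon\Big(\frac{j+1}2\Big)^Nb_j .$$
Put $T=1$ and $x=-c\,\xi$. Since $c^N=2^N$, we get
$$S|_{t=0}=\sum_m\epsilon^m\big((2m-1)!!\big)^N\frac{\xi^{Nm+1}}{(Nm+1)!}.$$
The inverse of this series is $\xi=\sum_m(-\epsilon)^mw_{N,m}\,s^{Nm+1}/(Nm+1)!$, which is the stated formula. For $n=3$, the invariant $\mathrm{OGW}_{d,2d}$ is $\pm2$ times Welschinger's invariant [ST1, Theorem 5]. ∎

**(c) The ellipsoid.** Here $X=\mathbb P^1\times\mathbb P^1$, and $-\phi_*$ exchanges the rulings $L_1,L_2$. Put $h=L_1+L_2$ and $T=T^h$. Then $q^{L_i}=-T$ and $\partial_h=2\vartheta$. At $t=0$,
$$h\star h=2\,\mathrm{pt}-2T\mathbf 1,\qquad h\star\mathrm{pt}=-Th .$$
The series $\lambda_s$ is invertible in $\mathbb R[T^{\pm1}]((s))[[t]]$, so we may set $t=0$ in (2). Write $S$ and $U$ for $s$ and $D_{\mathrm{pt}}s$ at $t=0$, regarded as functions of $x$ and $T$. Then
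$$4\vartheta^2S=-2\partial_xU-2T\partial_x^2S,\qquad \vartheta U=T\partial_x\vartheta S .$$
Hence $2\vartheta^3S=-T(2\vartheta+1)\partial_x^2S$.

We have $\lambda|_{t=0}=\sum W_d^QT^ds^{4d-2}/(4d-2)!$ with $W^Q_1=1$. With $x=\xi^2/2$, the inverse therefore has the form
$$S=\sum_m a_mT^{-m-1/2}\frac{\xi^{4m+1}}{(4m+1)!},\qquad a_0=1 .$$
Since $\partial_x=\xi^{-1}\partial_\xi$, the equation says $a_{m+1}=-(2m+1)^4a_m$. So at $T=1$ we have $s=f_4(\xi)$, and $x=\frac12g_4(s)^2$. ∎

## 4. Proof of Theorem 5

Apart from the classes of the exceptional curves, a class with a non-zero Welschinger or Gromov–Witten invariant has $d=B\cdot L\ge1$ and multiplicities between $0$ and $d$ [CZ, §5].

Give $T,s,x,t,y_i$ the *weights* $0,1,1,2,\varepsilon_i$. The coefficient of $T^d$ in $\lambda$ has weight $3d-2$. Thus
$$\lambda=T(s+y_1+\dots+y_r)+(\text{terms of weight}\ge4).$$
So $S$ exists and has the stated linear part. If $s$ is given degree $-1$, then $\lambda$ is homogeneous of degree $2$. Hence $S$ is homogeneous of degree $-1$. It solves (2) by Theorem 4.

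**(a)** A monomial $T^dx^ey^at^l$ of degree $-1$ has weight $3d+3e+1$. Suppose $F\ne0$ is a solution of degree $-1$ with zero linear part. Its lowest weight part $F_0$ then has weight $w\ge4$.

For $A\cdot L=d$, the term $n_A$ has weight $6d-2$. Relative to the operator $\partial_a\partial_b$ on the left of (2), the terms of (4) shift weight as follows:

- the classical term, by $-3$;
- a term proportional to $A$, by $6d-3$;
- a term proportional to $\mathbf 1$, by $6d-6$.

A term proportional to $\mathbf 1$ occurs only if $\ell(A)$ exceeds the number of point classes among $a,b$. So negative shifts come only from the classical term and the exceptional curves, and they equal $-3$. Zero shifts come only from the $\mathbf 1$-terms with $A=L$, or with $A$ equal to $L$ minus one exceptional curve.

Take the lowest weight part of (2). The pairs $(L,L)$ and $(E_i,E_i)$ give, in turn,
$$\partial_x\partial_tF_0=0,\qquad\partial_x\partial_{E_i}F_0=0 .$$
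The pairs $(E_i,E_j)$ with $i\ne j$, $(E_i,\mathrm{pt})$ and $(\mathrm{pt},\mathrm{pt})$ give
$$\partial_{E_i}\partial_{E_j}F_0=\partial_{E_i}\partial_tF_0=\partial_t^2F_0=0 .$$
Now $\partial_{E_i}=\varepsilon_iy_i\partial_{y_i}$ and $w\geq4$. So $F_0$ is a combination of monomials $T^dx^w$ and $T^dy_i^a$.

The pair $(L,\mathrm{pt})$ gives $T^2\partial_x^2F_0=-\partial_L\partial_tF_0=0$, which excludes $T^dx^w$. The pair $(L,E_i)$ then gives $\partial_L\partial_{E_i}F_0=0$. This excludes $T^dy_i^a$, because $a>0$ and $3d=w-1>0$. So $F_0=0$, a contradiction. ∎

**(b)** The equations (2) are invariant under $y_i\mapsto-y_i$ for each $i\le r$. Hence each component of $S$ with prescribed parities in $y_1,\dots,y_r$ is a solution. A component that is odd in two or more variables has zero linear part, so it vanishes by the proof of (a). ∎

**(c)** Set $t=0$. The surface $X$ is toric Fano, and its toric divisors are the six curves $C$. Let $u$ be a formal variable, and put
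$$\nabla_a=\delta_a+u\,a\star{},\qquad \delta_aq^A=(a\cdot A)q^A,\qquad [z]_k=z(z-1)\cdots(z-k+1).$$
Givental's mirror theorem [Gi] says that the $J$-function of $X$ equals its hypergeometric $I$-function. In $D$-module form, it gives for every $\gamma\in H_2(X;\mathbb Z)$ with $c_1\cdot\gamma\ge0$ the relation
$$\prod_{C\cdot\gamma>0}[\nabla_C]_{C\cdot\gamma}\,\mathbf 1=q^\gamma u^{c_1\cdot\gamma}\prod_{C\cdot\gamma<0}[\nabla_C]_{-C\cdot\gamma}\,\mathbf 1. \tag{9}$$

Here $q^A=(-1)^{c_1\cdot A}T^{2A}$. Define a linear map $M$ by $M(u^kq^Ab)=q^A(\frac12D_{\mathbf 1})^kD_bG$ for $b\in V$. Theorem 4 gives $M\circ\nabla_a=\frac12D_a\circ M$. Also $M(\mathbf 1)=-S$. Applying $M$ to (9), we get
$$\prod_{C\cdot\gamma>0}[\tfrac12\partial_C]_{C\cdot\gamma}\,S=T^{2\gamma}(\tfrac12\partial_x)^{c_1\cdot\gamma}\prod_{C\cdot\gamma<0}[\tfrac12\partial_C]_{-C\cdot\gamma}\,S. \tag{10}$$

By homogeneity,
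$$S=\sum c_\beta\,T^{2\beta}\frac{(2x)^{e(\beta)}}{e(\beta)!},$$
summed over $\beta\in\frac12H_2(X;\mathbb Z)$ with $e(\beta)\in\mathbb Z_{\ge0}$. Take two such classes $\beta,\beta'$ whose difference is integral. Equation (10) with $\gamma=\pm(\beta-\beta')$ gives
$$c_\beta\prod_{C\cdot\beta>C\cdot\beta'}[C\cdot\beta]_{C\cdot(\beta-\beta')}=c_{\beta'}\prod_{C\cdot\beta'>C\cdot\beta}[C\cdot\beta']_{C\cdot(\beta'-\beta)} .$$
If no $C\cdot\beta'$ is a negative integer, the product on the left is non-zero, and
$$c_\beta=c_{\beta'}\prod_C\frac{\Gamma(1+C\cdot\beta')}{\Gamma(1+C\cdot\beta)}. \tag{11}$$

There are eight cosets of $H_2(X;\mathbb Z)$ on which $e$ is integral. They are represented by $\beta'=-B/2$, where $B$ is one of
$$L,\qquad E_i,\qquad L-E_i-E_j,\qquad 2L-E_1-E_2-E_3 .$$
In each case $e(\beta')\in\{0,1\}$ and $C\cdot\beta'\in\{0,\pm\frac12\}$, so (11) applies.

For the last two types of $B$, the monomial $T^{-B}$ contains a negative power of some $y_i$, so $c_{\beta'}=0$. The linear part of $S$ gives $c_{-L/2}=\frac12$ and $c_{-E_i/2}=-1$. The corresponding products $\prod_C\Gamma(1+C\cdot\beta')$ are $\pi^{3/2}$ and $\pi^{3/2}/2$. Substituting these values in (11) proves (c). ∎

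## 5. Proofs of Theorems 2 and 3

### 5.1 A factorization of $f_N$

Let $N\in\{3,4\}$, $f=f_N$ and $g=g_N$. Put
$$p=1+(2x/N)^N,\qquad \rho=\tfrac1{16}(N-2)^2(2/N)^Nx^{N-2},$$
$$\mathcal L=p\,\partial_x^3+\tfrac32p'\partial_x^2+(\tfrac12p''+4\rho)\,\partial_x+2\rho' .$$
For $N=3$ we have $\rho=x/54$. A direct computation gives
$$\mathcal Lx^e=e(e-1)(e-2)\,x^{e-3}+(2/N)^N\big(e+\tfrac N2-1\big)^3x^{e+N-3}.$$
Taking $e=Nm+1$ and comparing coefficients shows that $\mathcal Lf=0$ for both values of $N$. Hence $f$ continues analytically along $[0,\infty)$.

Infinity is a regular singular point of $\mathcal L$, and the formula above shows that $f=O(x^{1-N/2}\log^2x)$ there. So $f\to0$. Since $f(0)=0$ and $f'(0)=1$, there is a smallest positive critical point $x_N$, and $f>0$ on $(0,x_N]$.

Let dots denote $d/dz$. Define $\xi(z)$ by
$$\ddot\xi=\tfrac12p'(\xi),\qquad \xi(0)=0,\qquad \dot\xi(0)=1 .$$
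Then $\dot\xi^2=p(\xi)$, and $\xi/z$ is a series in $z^N$ with non-negative coefficients. On its positive interval of existence, $\xi$ increases from $0$ to $\infty$. Define $z_*$ by $\xi(z_*)=x_N$.

Put $F=f\circ\xi$ and $\varrho=\rho\circ\xi$. The equation $\mathcal Lf=0$ becomes
$$\dddot F+4\varrho\dot F+2\dot\varrho F=0 .$$
This is the classical equation satisfied by products of solutions of $\ddot u+\varrho u=0$. Let $u_1,u_2$ be the solutions with $(u(0),\dot u(0))=(1,0)$ and $(0,1)$. Comparing initial values gives
$$F=u_1u_2. \tag{12}$$

### 5.2 Proof of Theorem 2

Let $N=3$ and $v_0=\sqrt3/2$. On the ray $\tau=\frac12+iv$, $v\ge v_0$, the Eisenstein series $\mathsf E_2,\mathsf E_4,\mathsf E_6$ are real, and $\mathsf E_6>0$. Put $\nu=|\eta(\tau)|^{-2}$. Since $e^{2\pi i\tau}<0$, we have $\mathsf E_6^2-\mathsf E_4^3=1728\,\nu^{-12}$. Put
$$x=\tfrac18\mathsf E_4\nu^4=\tfrac18\sqrt[3]{-j}.$$
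With primes denoting $d/dv$, Ramanujan's identities give
$$\nu'=\frac\pi6\mathsf E_2\nu,\qquad \nu''=\frac{\pi^2}{36}\mathsf E_4\nu,\qquad x'=\frac\pi{12}\mathsf E_6\nu^4 .$$

Define $z(v)$ by $z(v_0)=0$ and $z'=2\sqrt3\,\pi\nu^{-2}$. Then $\dot x>0$ and $\dot x^2=\mathsf E_6^2\nu^{12}/1728=p(x)$. Also $x(v_0)=0$, so $x=\xi(z)$.

For any affine function $a(v)$, the function $u=a/\nu$ satisfies
$$\ddot u=\frac{\nu^2(\nu^2u')'}{12\pi^2}=-\frac{\nu^2a\,\nu''}{12\pi^2}=-\frac x{54}\,u=-\varrho u .$$
At $v_0$ we have $\mathsf E_2=2\sqrt3/\pi$, so $\nu'/\nu=1/(2v_0)$ there. Hence $u_1$ is a multiple of $(v+v_0)/\nu$, and $u_2$ is a multiple of $(v-v_0)/\nu$. By (12), $F$ is a multiple of $(v^2-\frac34)\nu^{-2}$. The condition $\dot F(0)=1$ shows that the factor is $2\pi$.

This proves the first assertion. The second follows from Theorem 1(a). ∎

### 5.3 Proof of Theorem 3(a)

We must locate the singularities of $g$ on its circle of convergence. The key step is that $z/F$ has non-negative Taylor coefficients.

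The functions $\alpha=-\dot u_1/u_1$ and $\beta=1/z-\dot u_2/u_2$ are holomorphic at $0$ and vanish there. They satisfy
$$\dot\alpha=\alpha^2+\varrho,\qquad \dot\beta+2\beta/z=\beta^2+\varrho. \tag{13}$$
Since $\varrho$ has non-negative coefficients, induction shows that $\alpha$ and $\beta$ do too. Both begin with a positive multiple of $z^{N-1}$. Therefore
$$\varphi(z):=\frac z{F(z)}=\exp\int_0^z(\alpha+\beta)$$
is a series in $z^N$ with non-negative coefficients, and its coefficient of $z^N$ is positive.

Both $\varphi$ and $\xi$ are analytic along $[0,z_*]$. By Pringsheim's theorem their radii of convergence exceed $z_*$. From $\dot F(z_*)=0$ we get
$$s_N\dot\varphi(z_*)=1,\qquad \ddot F(z_*)=-z_*\ddot\varphi(z_*)/\varphi(z_*)^2<0 .$$
In particular $f''(x_N)<0$.

The inverse series $Z(s)$ of $F$ satisfies $Z=s\,\varphi(Z)$. So its coefficients are non-negative, and those of $s$ and $s^{N+1}$ are positive. It is analytic along $[0,s_N)$ and tends to $z_*$ at $s_N$. By Pringsheim's theorem and monotone convergence, it converges for $|s|\le s_N$.

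Suppose $|s|=s_N$ and $s^N\ne s_N^N$. Then $|Z(s)|<z_*$, and so $|s\,\dot\varphi(Z(s))|<1$. By the implicit function theorem, $Z$ continues analytically across $s$.

It follows that, for some $\delta>0$, the function $g=\xi\circ Z$ is analytic on the star-shaped domain
$$\Delta=\{|s|<s_N+\delta\}\setminus\bigcup_{\zeta^N=1}\zeta\,[s_N,\infty).$$
Near $s_N$ it is a convergent series in $\sqrt{s_N-s}$:
$$g(s)=x_N-\sqrt{2(s_N-s)/|f''(x_N)|}+\cdots. \tag{14}$$

We apply singularity analysis [FS, Theorem VI.5]: on such a domain, the coefficient asymptotics are the sum of those given by the local expansions at the singular points. Since $g(\zeta s)=\zeta g(s)$, the $N$ singular points contribute equally when $k\equiv1\pmod N$. Finally,
$$[s^k]\big(-\sqrt{1-s}\big)=\frac{1+O(1/k)}{2\sqrt\pi\,k^{3/2}} .$$
Together with (14), this proves (a). ∎

### 5.4 Proof of Theorem 3(b)

Let $X=\mathbb P^2$ and $N=3$. At $T=1$ write
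$$\lambda=\sum_l\lambda^{[l]}(s)\frac{t^l}{l!},\qquad S=\sum_lS^{[l]}(x)\frac{t^l}{l!}.$$
Then $\lambda^{[0]}=g$, $S^{[0]}=f$, and
$$\lambda^{[l]}=\sum_dW_{d,l}\,\frac{s^{3d-2-2l}}{(3d-2-2l)!}.$$

*Analytic continuation.* The relation $R_{L,L}=0$ reads
$$\lambda_{\mathrm{pt}}=\lambda_L^2-\Omega_{L,L}\lambda_s-\sum_dd^2\big(d\,n_{dL}\lambda_L+\tfrac12n_{dL}'\big).$$
By homogeneity, $\partial_L$ acts on each $t$-coefficient as $\frac13s\partial_s$ plus a constant. So $\lambda^{[l+1]}$ is a polynomial in $s$ and in $\lambda^{[0]},\dots,\lambda^{[l]}$, their derivatives and their primitives. By induction, every $\lambda^{[l]}$ is analytic on $\Delta$.

Similarly, $\partial_L$ acts on $S^{[l]}$ as $(2l-1-2x\partial_x)/3$. Equation (2) with $a=b=L$ then expresses $\partial_xS^{[l+1]}$ through $S^{[0]},\dots,S^{[l]}$ and their derivatives, with polynomial coefficients. So every $S^{[l]}$ is analytic along $[0,\infty)$.

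*The leading singularity.* Put $K(x,t)=S-f$. Lagrange's formula gives
$$\lambda=g(s)+\sum_{j\ge1}\frac{(-1)^j}{j!}\,\partial_s^{j-1}\Big(g'(s)\,K(g(s),t)^j\Big).$$
Only the terms with $j\le l$ contribute to $\lambda^{[l]}$. Put $\mu=-S^{[1]}(x_3)$; we show below that $\mu>0$. By (14), for $l\ge1$ the function $\lambda^{[l]}$ is a Laurent series in $\sqrt{s_3-s}$. Its leading term comes from $j=l$ and equals the leading term of $\mu^l\,\partial_s^lg$.

The series $\lambda^{[l]}$ is supported on one residue class modulo $3$, so the three singular points again contribute equally. With $k=3d-2$, singularity analysis gives
$$\frac{W_{d,l}}{(k-2l)!}\sim(\mu s_3k)^l\,\frac{W_d}{k!}.$$
Therefore $W_{d,l}\sim\big(\mu s_3/(3d)\big)^lW_d$.

*The constant.* The equations (8) say
$$\partial_xS^{[1]}=-\tfrac19(4x^2f''+8xf'+f),\qquad S^{[1]}=2x\,\partial_xS^{[1]}-3f'' .$$
Hence
$$-9S^{[1]}=27p\,f''+16x^2f'+2xf. \tag{15}$$

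Now evaluate at $z_*$, where $f'=0$ and $pf''=\ddot F$. From $\dot F=0$ and (12) we get $\dot u_2/u_2=\alpha$. The Wronskian of $u_1,u_2$ is $1$, so $2\alpha s_3=1$. Also $\ddot F=-2s_3(\varrho+\alpha^2)$ and $x_3=54\varrho$. So (15) gives $\mu=6s_3(\varrho-\alpha^2)$, and
$$\frac{\mu s_3}3=2s_3^2(\varrho-\alpha^2)=\frac{x_3s_3^2}{27}-\frac12=\kappa .$$

It remains to show that $\varrho>\alpha^2$ at $z_*$. The series $\alpha$ has non-negative coefficients and begins with $z^2$, so $z_*\dot\alpha\ge2\alpha$. Also $z_*\alpha<z_*(\alpha+\beta)=1$. By (13),
$$\varrho=\dot\alpha-\alpha^2\ \ge\ 2\alpha/z_*-\alpha^2\ >\ \alpha^2 .$$
So $\mu$ and $\kappa$ are positive. ∎
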